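\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\title{Polytopes have almost linearly many flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\A}{\mathcal{A}}
\newcommand*{\B}{\mathcal{B}}
\newcommand*{\Cone}{\mathcal{C}}
\newcommand*{\LL}{\mathcal{L}}
\newcommand*{\Fam}{\mathcal{S}}
\newcommand*{\veps}{\varepsilon}
\newcommand*{\dd}{\mathbf{d}}
\DeclareMathOperator{\flags}{flags}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We show that a convex polytope of fixed dimension with $N$ faces has at most
$N^{1+o(1)}$ complete flags, which answers a question of B\'ar\'any up to the
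$o(1)$ term. The bound comes from an almost linear bound on incidences between
faces of consecutive dimensions.
\end{abstract}

\section*{Introduction}
Polytopes in this paper are convex. A \emph{flag} of a $d$-dimensional polytope
$\Pi$ is a maximal chain of faces
$\emptyset=F_0\subset F_1\subset\dotsb\subset F_{d+1}=\Pi$. We write
$\flags(\Pi)$ for the number of flags, and $N(\Pi)$ for the number of faces.
The flags correspond to the maximal simplices of the barycentric subdivision,
and plainly $\flags(\Pi)\geq N(\Pi)/(d+2)$. B\'ar\'any (see \cite{kalai}) asked
whether, conversely,
\begin{equation}\label{eq_barany}
\flags(\Pi)\leq c_d\,N(\Pi).
\end{equation}
This is easy for simple and for simplicial polytopes, and it follows from
Euler's formula if $d\leq 4$. For general polytopes, the upper bound theorem of
Bayer and Billera \cite{bayer_billera} gives $O(N^{\lfloor d/2\rfloor})$ flags,
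where $N=N(\Pi)$. Bondarenko and Poliakova \cite{bp} recently obtained the first
exponent that does not depend on $d$. They prove the bound $O(N^4)$, and state
that a modification of their argument gives $O(N^2)$. For $d=5$ they deduce
$O(N^{4/3})$ from the Szemer\'edi--Trotter theorem for flats \cite{kssy}.

We do not prove \eqref{eq_barany} itself, but we show that its exponent is
correct in every dimension.
\begin{theorem}[Proof is on p.~\pageref{pf_flags}]\label{thm_flags}
For every $d$ and $\veps>0$ there is a constant $C$ such that every
$d$-dimensional polytope $\Pi$ satisfies $\flags(\Pi)\leq C\,N(\Pi)^{1+\veps}$.
\end{theorem}
Call a pair of faces $(G,F)$ an \emph{incidence} if $G$ is a facet of $F$.
Among $N$ arbitrary flats of consecutive dimensions there can be on the order of
$N^{4/3}$ containments. Our main result is that faces of a polytope behave very
differently.
\begin{theorem}[Proof is on p.~\pageref{pf_hasse}]\label{thm_hasse}
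For every $d$ and $\veps>0$ there is a constant $C$ such that any $N$ faces of
a $d$-dimensional polytope form at most $CN^{1+\veps}$ incidences.
\end{theorem}
In particular, the Hasse diagram of the face lattice has almost linearly many
edges. Nothing is assumed about the coordinates of the polytope.

The geometric reason for Theorem~\ref{thm_hasse} is as follows. If the
incidences are numerous, then some face $F$ is adjacent, across two of its
facets $G_1$ and $G_2$, to faces $H_1$ and $H_2$ that lie much closer to each
other than to $F$. Let $\ell_1$ and $\ell_2$ be the equations of $G_1$ and
$G_2$ in $F$. A supporting functional of $H_1$ restricts to a multiple of
$\ell_1$ on $F$, and to nearly a multiple of $\ell_1-\ell_2$ on $H_2$. If $H_2$
has the same shape as $F$, then $\ell_1-\ell_2$ changes sign on it, which is
absurd. An obstruction of a similar kind is the five-pair lemma of Cheng, Mo and
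Ding \cite{cmd}, who use it to bound the number of closest red--blue pairs in
$\R^3$. Most of our work goes into making sense of ``closer'' and ``same shape''
for faces that may be arbitrarily thin. For the former we develop a normal form
for dense point--line incidences. For the latter we use partitions in which a
hyperplane cuts few parts, which go back to Yao and Yao \cite{yao_yao}.

\section*{From incidences to flags}
\paragraph{Review of coarse dimension}
To keep track of powers of $N$ we use the coarse dimension of Hrushovski
\cite{hrushovski}; see also \cite[Section~2]{bays_breuillard}. Consider the
structure consisting of the reals and the hereditarily finite sets built from
them, with membership, the field operations, exponentiation, cardinality and
Skolem functions. We work in its ultrapower by a non-principal ultrafilter on
$\mathbb{N}$, which is $\aleph_1$-saturated. Vectors, polytopes and finite sets
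are understood in the ultrapower. Dimensions and constants are standard reals.

Fix an infinite integer $N$ and a countable set $M$ of parameters, the
\emph{base}. Everything is definable with parameters from $M$ unless we say
otherwise. For an element $a$ and a countable tuple $e$, let $\dd(a/e)$ be the
infimum of the standard parts of $\log_N\abs{X}$ over the finite sets $X\ni a$
that are definable from $e$. We omit $e$ if it is empty. A \emph{copy} of $a$
over $e$ is an element with the same type over $M\cup e$. Elements $a,a'$ of
finite dimension are \emph{independent} over $e$ if $\dd(a/a'e)=\dd(a/e)$. We use
the following standard facts about elements of finite dimension.
\begin{enumerate}
\item We have $\dd(ab/e)=\dd(a/e)+\dd(b/ae)$. Dimension does not increase when
$e$ grows, and is continuous under increasing unions of parameters.
\item Every non-empty $e$-definable finite set $X$ has a \emph{generic} element,
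one whose dimension over $e$ is the standard part of $\log_N\abs{X}$. Given
$a,e,e'$, there is a copy $a'$ of $a$ over $e$ with $\dd(a'/ee')=\dd(a/e)$.
\item By saturation, there is a finite set of $N^{\dd(a)+o(1)}$ copies of $a$.
No finite set of copies has a larger exponent.
\item If $a,a'$ are independent over $e$, and $\dd(b/ae)=\dd(b/a'e)=0$, then
$\dd(b/e)=0$. This follows from the first fact.
\end{enumerate}
Let $[x]_\rho$ be the result of rounding the coordinates of $x$ down to
multiples of $\rho$. If $\rho$ is definable and $\abs{x-y}=O(\rho)$, then
$\dd([x]_\rho/y)=0$. When we compare or round linear subspaces, we identify them
with their orthogonal projections.

Both our theorems follow from the next one.
\begin{theorem}[Proof is on p.~\pageref{pf_main}]\label{thm_main}
Let $(G,F)$ be an incidence in a definable polytope of standard dimension, with
$\dd(GF)<\infty$. Then $\dd(G/F)=0$ or $\dd(F/G)=0$.
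\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm_hasse}]\label{pf_hasse}
A sequence of counterexamples gives an infinite $N$, a polytope, and a set of
$N$ faces with at least $N^{1+\veps}$ incidences. Put them into $M$. A generic
incidence has $\dd(GF)\geq1+\veps$ and $\dd(G),\dd(F)\leq 1$, contrary to
Theorem~\ref{thm_main}.
\end{proof}

To pass to flags we use the fact that exchanging one face permutes the flags,
as is done in \cite{fvw,bp}.
\begin{proof}[Proof of Theorem~\ref{thm_flags}]\label{pf_flags}
A sequence of counterexamples gives a polytope, which we put into $M$, with $N$
faces and a generic flag $\Phi$ of dimension at least $1+\veps$. The $i$'th
\emph{flip} replaces $F_i$ by the only other face $F_i'$ strictly between
$F_{i-1}$ and $F_{i+1}$. Flips are definable bijections, so every flag reached
from $\Phi$ by a standard number of flips is generic. Fix $\gamma>0$, and among
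these flags pick one for which $\sum_i\dd(F_i)$ is within $\gamma$ of the
supremum.

Put $u_i=\dd(F_i)-\dd(F_{i-1})$. By Theorem~\ref{thm_main},
\[
\dd(F_i/F_{i-1})=\max(u_i,0),\qquad \dd(F_{i-1}/F_i)=\max(-u_i,0).
\]
The parts of the flag below and above $F_i$ are independent over $F_i$, for
otherwise an independent copy of the upper part would give a flag of larger
dimension. Suppose $u_{i+1}>0$. As $F_{i+1}$ is the join of $F_i$ and $F_i'$,
\[
\dd(F_i'/F_{i-1})\geq\dd(F_{i+1}/F_{i-1}F_i)=u_{i+1}>0.
\]
So Theorem~\ref{thm_main} gives
$\dd(F_i')\geq\dd(F_{i-1})+u_{i+1}=\dd(F_i)+u_{i+1}-u_i$. If $u_i<0$, the same
inequality follows dually from $F_{i-1}=F_i\cap F_i'$. One of these two cases
applies whenever $u_{i+1}>u_i$. Hence $u_{i+1}\leq u_i+\gamma$ for all $i$.

Let $j$ be the last index with $u_j>0$. Then $u_i\geq-d\gamma$ for $i\leq j$, and
\[
1+\veps\leq\sum_i\max(u_i,0)\leq\dd(F_j)+d(d+1)\gamma\leq 1+d(d+1)\gamma.
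\]
This is false for small $\gamma$.
\end{proof}

\section*{Expanding pairs and labellings}
For a pair $(G,F)$ of finite dimension and a countable tuple $e$ put
\begin{align*}
\cost(e)&=\dd(GF)-\dd(GF/e),\\
\loss(e)&=\bigl(\dd(G/F)-\dd(G/Fe)\bigr)+\bigl(\dd(F/G)-\dd(F/Ge)\bigr).
\end{align*}
Each of the two brackets is at most $\cost(e)$, and
$\cost(eb)\leq\cost(e)+\dd(b/e)$, with equality if $\dd(b/GFe)=0$. If
$\dd(b/GF)=0$, then $\dd(b)=\cost(b)\leq\cost(e)+\dd(b/e)$.

Call the pair \emph{$\Gamma$-expanding} if $\cost(e)\leq\Gamma\loss(e)$ for all
$e$. This property passes to copies, and survives adding parameters of cost zero
to the base. It implies that
\begin{equation}\label{eq_common}
\dd(b)\leq\Gamma\,\dd(b/F)\qquad\text{whenever }\dd(b/G)=0,
\end{equation}
and likewise with $G$ and $F$ interchanged.
\begin{lemma}\label{lem_expand}
For every $\Gamma\geq1$ there is a countable $e$ with
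$\Gamma\loss(e)\leq\cost(e)$ such that $(G,F)$ is $\Gamma$-expanding over the
base $M\cup e$.
\end{lemma}
\begin{proof}
As long as some tuple violates the definition, add it to the base, taking unions
at limit stages. Each addition strictly increases
$\Gamma\bigl(\dd(G/F)+\dd(F/G)\bigr)-\dd(GF)$, so the process stops at a
countable ordinal. The total increase is $\Gamma\loss(e)-\cost(e)$.
\end{proof}

A \emph{configuration} is a pair $(G,F)$ of finite dimension together with
vectors $a=a_G$, $p=p_F$ and matrices $Q_G$, $P_F$ of standard sizes, which are
definable functions of their subscripts, such that
\begin{equation}\label{eq_split}
P_F=Q_G+p_Fa_G^{\mathsf T},\qquad \dd(a/F)>0,\qquad\dd(p/G)>0.
\end{equation}
The equation says that the point $(p_F,P_F)$ lies on a line determined by $G$.
The next lemma says that in suitable coordinates a single function $h$ measures
the cost of approximating any coordinate.
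\begin{lemma}[Proof is on p.~\pageref{pf_normal}]\label{lem_normal}
Let $(G,F)$ be a $\Gamma$-expanding configuration. After replacing it by a copy
and enlarging the base at cost zero, we can write $a$ and $p$ as images of
vectors $\bar a$ and $\bar p$ with coordinates in $[-1,1]$ under definable
injective affine maps, so that the following holds. There are a constant $C$, a
set of definable numbers in $(0,1]$ called \emph{scales}, and a non-increasing
function $h$ from the scales to a bounded set of non-negative standard reals.
The scales include all numbers in $(0,1]$ definable over the original base, and
are closed under products and roots. Moreover:
\begin{enumerate}
\item[(a)] We have $h(1)=0$, $h(\rho/2)=h(\rho)$ and $h(\rho^2)\leq Ch(\rho)$. For
every small enough standard $c>0$ there is a scale with $c\leq h(\rho)\leq Cc$.
\item[(b)] If $t$ is the value of a definable affine function at $\bar a$ or at
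$\bar p$, and $\abs{t}\leq1$, then $\dd([t]_\rho)\leq Ch(\rho)$.
\item[(c)] If $\chi$ is any affine function with gradient of length at least $1$,
and $\abs{\chi(\bar a)}\leq\rho$ or $\abs{\chi(\bar p)}\leq\rho$, then
$\cost(\chi)\geq h(\rho)/C$.
\end{enumerate}
\end{lemma}

The last tool is a statement about ordinary finite graphs, and so it transfers
to the ultrapower. Let $k\geq2$, $\tau=1/(4k+4)$ and $\delta>0$. Let $X$ be a
bipartite graph with edges written $(G,F)$, in which every $F$ has degree at most
$\Delta$. Suppose that each $F$ carries a set $\Omega_F\subset\R^k$. Suppose that
each $G$ carries a linear functional $l_G$ from a finite set $\LL$, and a set
$Y_G$ of at most $k$ points, such that $\abs{l_G}\leq\delta$ on $Y_G$, and
$Y_G\subset\Omega_F$ for all $(G,F)\in X$. Call $(G,G')$ \emph{close} if
$\abs{l_{G'}}\leq\delta/\tau$ on $Y_G$. Write $l\prec_F l'$ if
\[
l'(x)-l(x)>\tau\max\bigl(\abs{l(x)},\abs{l'(x)}\bigr)+\delta
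\qquad\text{for some }x\in\Omega_F.
\]
\begin{lemma}[Proof is on p.~\pageref{pf_labels}]\label{lem_labels}
For every $\beta>0$ there are $K=K(k,\beta)$ and a labelling $\Lambda$ of the
edges of $X$ by at most $(2\abs{\LL})^K$ labels such that, for every $F$ and every
set $\Fam$ of its neighbors, one of the following holds:
\begin{enumerate}
\item There are $G_1,G_2\in\Fam$ such that $l_{G_1}\prec_H l_{G_2}$ whenever
$i\in\{1,2\}$, $(G_i,H)\in X$ and $\Lambda(G_i,H)=\Lambda(G_i,F)$;
\item The neighbors of $F$ form at least
$K^{-1}(\abs{\Fam}/\Delta)^K\abs{\LL}^{-\beta}\Delta^2$ close ordered pairs.
\end{enumerate}
\end{lemma}

\section*{Incidences between faces}\label{pf_main}
In this section we prove Theorem~\ref{thm_main}. Suppose that both $\dd(G/F)$ and
$\dd(F/G)$ are positive. By Lemma~\ref{lem_expand} with a large $\Gamma$, we may
assume in addition that $(G,F)$ is $\Gamma$-expanding.

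\paragraph{Coordinates}
Let $\Cone\subset\R^{d+1}$ be the cone over the polytope, and let $\Cone^*$ be
the set of linear functionals that are non-negative on it. Choose a definable
splitting $\R^{d+1}=\R^k\times\R^n$ in general position, with $k=\dim F+1$. The
linear span of $F$ is the graph of a matrix $A_F=(p_F\mid P_F)$ with first column
$p_F$. The span of $G$ is the part of this graph over the kernel of a functional
$\ell_G=(1,a_G)$. If $F$ and $H$ share the facet $G$, then
\begin{equation}\label{eq_rankone}
A_F-A_H=(p_F-p_H)\,\ell_G.
\end{equation}
So $Q_G=P_F-p_Fa_G^{\mathsf T}$ depends only on $G$. Since $(a,F)$ determines $G$
and $(p,G)$ determines $F$, we have a configuration.

Apply Lemma~\ref{lem_normal}. Invertible affine changes of $a$ and $p$ are
induced by linear changes of coordinates in $\R^{d+1}$, so we may assume that
$a=(\bar a,0)$ and $p=(\bar p,0)$. In the rows and columns that correspond to the
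zero coordinates, $P_F$ and $Q_G$ agree. Elsewhere they differ by at most $1$.
By \eqref{eq_common}, the former entries of $P_F$ and the integer parts of the
latter have dimension zero. Add them to the base and subtract them by a shear.
Now the spans of all copies of $F$ lie in the coordinate subspace given by the
zero rows, and the spans of all copies of $G$ contain the coordinate vectors
given by the zero columns. Intersect $\Cone$ with that subspace, divide by these
vectors, and keep the notation $\Cone,k,n$.

We now have $a=\bar a$, $p=\bar p$, and $A_F$ is bounded. The span of $G$ still
contains a non-zero vector of $\Cone$. Also, some non-zero element of $\Cone^*$
vanishes on the span of $F$, because a functional exposing $F$ does not vanish on
another copy of $F$. These are the only properties of faces that we shall need.

Below, $C$ denotes constants that depend only on the data fixed so far. For every
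scale $\rho$,
\begin{equation}\label{eq_cells}
\dd\bigl([a]_\rho,[A_F]_\rho\bigr)\leq Ch(\rho),\qquad
\dd([a_1]_\rho/F)\geq h(\rho)/C.
\end{equation}
Indeed, (b) handles $a$ and $p$. The rounding $[Q_G]_\rho$ has dimension zero over
$(F,[a]_\rho)$, so \eqref{eq_common} handles $Q_G$, and hence $P_F$. The second
inequality follows from (c) and \eqref{eq_common}.

\paragraph{Choice of scales}
Put
\[
\Omega^\veps(F)=\bigl\{x\in\R^k:\abs{x}\leq1,\ \dist\bigl((x,A_Fx),\Cone\bigr)\leq\veps\bigr\},
\qquad \Omega^\veps(G)=\Omega^\veps(F)\cap\ker\ell_G.
\]
By \eqref{eq_rankone} the second set does not depend on $F$. Call a subset of the
unit ball \emph{$(s,\lambda)$-wide} if some $s$ of its vectors span a
parallelepiped of volume at least $\lambda$. A unit vector in the span of such
vectors is their combination with coefficients at most $1/\lambda$ in absolute
value. If these vectors lie in a set that is not $(s+1,\rho)$-wide, then that
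whole set is within $\rho/\lambda$ of their span.

Call $s$ \emph{good} if for every constant $L$ there are scales $\veps,\lambda$
such that $h(\veps)>Lh(\lambda)$ and $\Omega^\veps(G)$ is $(s,\lambda)$-wide. Then
$1$ is good, with $\lambda=1$, and $k$ is not. Fix a good $s$ for which $s+1$ is
not good. Thus there is a constant $C_0\geq1$ such that, for all scales
$\rho',\rho$,
\begin{equation}\label{eq_notgood}
\Omega^{\rho'}(G)\text{ is not $(s+1,\rho)$-wide if }h(\rho')>C_0h(\rho).
\end{equation}
We allow $C$ to depend on $C_0$. Let $\beta>0$ be small in terms of the constants
$C$, let $K=K(k,\beta)$, and let $L$ be large in terms of all of these. Write
$\rho\ll\rho'$ if $h(\rho)>Lh(\rho')$. By (a), this implies that $\rho$ is
infinitesimal and $\rho\leq(\rho')^{100}$. Choose scales
\[
\veps\ll\eta_1\ll\dotsb\ll\eta_{n+1}\ll\theta_{n+1}\ll\dotsb\ll\theta_1\ll\lambda
\]
such that $\Omega^\veps(G)$ is $(s,\lambda)$-wide, and such that for each $r\leq n$
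there is a chain of standard length
\begin{equation}\label{eq_chain}
\eta_r\ll\sigma_m\ll\dotsb\ll\sigma_0=\eta_{r+1}
\qquad\text{with }m\geq Lh(\veps)/h(\eta_r).
\end{equation}
To do so, start from $\veps$ and use (a) to divide $h$ by a factor between $L$ and
$CL$ at each step. The number of steps needed to reach $\theta_1$ is bounded
independently of $\veps$, and so is $h(\veps)/h(\theta_1)$. Since $s$ is good,
suitable $\veps$ and $\lambda$ exist.

Choose definably a set $Y_G$ of $s$ vectors showing that $\Omega^\veps(G)$ is
$(s,\lambda)$-wide, and let $U(G)$ be their span.

\paragraph{A second normal form}
Let $X$ be a finite set of $N^{\dd(GF)+o(1)}$ copies of $(G,F)$. We may assume that
$(G,F)$ is generic in $X$, so that $\cost(X)=0$. The maximum degree of an $F$ in
$X$ is $\Delta=N^{\dd(G/F)+o(1)}$. For each $r\leq n$ apply Lemma~\ref{lem_labels}
with
\[
\Omega_F=\Omega^\veps(F),\qquad l_G=(1,[a_G]_{\eta_r}),\qquad\delta=\sqrt{\eta_r}.
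\]
By \eqref{eq_cells} we can take $\abs{\LL}\leq N^{Ch(\eta_r)}$. Let $\Lambda$ be the
$n$-tuple of the resulting labellings, chosen definably from $X$, and put
$\tilde G=(G,\Lambda(G,F))$. The label has dimension $u\leq CKh(\eta_1)$ over $X$.

Apply Lemma~\ref{lem_expand} to $(\tilde G,F)$ over $M\cup\{X\}$, with a very large
$\Gamma'\geq2\Gamma$. Call the new base $M'$, and write $\dd'$ for dimension over
it. Let $\mu$ be the loss for $(\tilde G,F)$. The loss for $(G,F)$ is at most
$\mu+u$, and so
\[
\Gamma'\mu\leq\cost(M')\leq\Gamma(\mu+u).
\]
Hence $\cost(M')\leq2\Gamma u\leq CKh(\veps)/L$, and we can choose $\Gamma'$ so that
$\mu\leq h(\theta_1)$. As $L$ is large, $(\tilde G,F)$ is a configuration over $M'$.
By \eqref{eq_cells},
\begin{equation}\label{eq_slopes}
\dd'([a_1]_\rho/F)\geq h(\rho)/C-\mu\geq h(\rho)/2C\qquad\text{if }h(\rho)\geq\sqrt{L}\,h(\theta_1).
\end{equation}

Apply Lemma~\ref{lem_normal} to this configuration, enlarging $M'$ accordingly. We
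get a function $h'$ and a representation $p_F=p_0+Tq_F$, where the coordinates of
$q_F$ lie in $[-1,1]$. We have no control over the new constant, and use only one
consequence of the lemma. By (b) and \eqref{eq_slopes}, $h'(\rho)>0$ for all $\rho$
as in \eqref{eq_slopes}. So by (c), for these $\rho$,
\begin{equation}\label{eq_second}
\dd'\bigl(v,[v\cdot q_F]_\rho\bigr)>0\qquad\text{for every unit vector }v.
\end{equation}

If a unit row vector $\zeta$ had $\abs{\zeta T}\leq\sqrt\veps$, then we could take it
to be $M'$-definable, and $\abs{\zeta(p-p_0)}\leq C\sqrt\veps$. By (c) for the first
normal form, this would give $\cost(M')\geq h(\veps)/C$, which is false. Thus $T$ is
invertible, and
\begin{equation}\label{eq_T}
\lVert T^{-1}\rVert\leq1/\sqrt\veps.
\end{equation}

For $z=(z_0,\zeta)\in\Cone^*$ let $v(z)=\zeta T$, and let $z_F=z_0+\zeta A_F$ be the
restriction of $z$ to the span of $F$, viewed as a functional on $\R^k$. By
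\eqref{eq_rankone}, if $F$ and $H$ share the facet $G$, then
\begin{equation}\label{eq_step}
z_F-z_H=\bigl(v(z)\cdot(q_F-q_H)\bigr)\,\ell_G.
\end{equation}
From now on, $H$ is a copy of $F$ over $M'\cup\{\tilde G\}$ that is independent of $F$
over this set. Note that $(G,H)\in X$ and $\Lambda(G,H)=\Lambda(G,F)$.

\begin{lemma}\label{lem_jump}
There are $r\leq n$ and $z\in\Cone^*$ with $\abs{v(z)}\leq1$, $\abs{z_H}\leq\eta_r$ and
$\abs{z_F}>\eta_{r+1}$.
\end{lemma}
\begin{lemma}\label{lem_few}
For each $r\leq n$ we have $\dd'([q_H]_{\eta_{r+1}}/F)\leq Ch(\eta_r)/L$.
\end{lemma}

\begin{proof}[Proof that Lemmas~\ref{lem_jump} and \ref{lem_few} imply Theorem~\ref{thm_main}]
Take $r$ from Lemma~\ref{lem_jump}, and write $\eta=\eta_r$, $\eta'=\eta_{r+1}$ and
$\omega=\tau\eta'/2kn$. Let $\Fam$ be the set of neighbors $G_1$ of $F$ in $X$ for which
there are $H_1$ and $z\in\Cone^*$ such that
\begin{gather*}
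(G_1,H_1)\in X,\qquad\Lambda(G_1,H_1)=\Lambda(G_1,F),\qquad[q_{H_1}]_\omega=[q_H]_\omega,\\
\abs{v(z)}\leq1,\qquad\abs{z_{H_1}}\leq\eta,\qquad\abs{z_F}>\eta',
\end{gather*}
and $v(z)\cdot(q_F-q_{H_1})$ has a prescribed sign. We prescribe the sign so that
$G\in\Fam$. Since $\Fam$ is definable from $M'$, $F$ and $[q_H]_\omega$,
Lemma~\ref{lem_few} and the bound on $\mu$ give
\begin{equation}\label{eq_S}
\abs{\Fam}\geq\Delta N^{-Ch(\eta)/L}.
\end{equation}

We claim that the first alternative of Lemma~\ref{lem_labels} fails for the $r$'th
labelling. Let $G_1,G_2\in\Fam$ have witnesses $H_1,H_2$, and write
$\ell_i=\ell_{G_i}$. Let $z$ be the functional that goes with $H_1$, and put
$c_i=v(z)\cdot(q_F-q_{H_i})$. By \eqref{eq_step},
\[
z_F=z_{H_1}+c_1\ell_1,\qquad z_{H_2}=z_{H_1}+c_1(\ell_1-\ell_2)+(c_1-c_2)\ell_2.
\]
The first equation gives $\abs{c_1}\geq\eta'/2k$, and hence
$\abs{c_1-c_2}\leq n\omega\leq\tau\abs{c_1}$. By \eqref{eq_T} we have
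$\abs{z}\leq C/\sqrt\veps$. As $z$ is non-negative on $\Cone$, it follows that
$z_{H_2}\geq-C\sqrt\veps$ on $\Omega^\veps(H_2)$. Dividing by $\abs{c_1}$, we obtain
\[
\sign(c_1)\,(\ell_2-\ell_1)(x)\leq\tau\abs{\ell_2(x)}+C\eta/\eta'
\qquad\text{for all }x\in\Omega^\veps(H_2).
\]
Rounding $\ell_i$ to $l_{G_i}$ changes the two sides by at most $C\eta$, and
$C\eta/\eta'<\sqrt\eta$. So if the prescribed sign is positive, then
$l_{G_1}\not\prec_{H_2}l_{G_2}$. If it is negative, then interchanging the indices
gives $l_{G_1}\not\prec_{H_1}l_{G_2}$. This proves the claim.

Therefore the second alternative holds. By \eqref{eq_S} and the choice of $L$, the
neighbors of $F$ form at least $\Delta^2N^{-C\beta h(\eta)}$ close pairs. Let
$(G_1,G_2)$ be a generic one. Then
\begin{equation}\label{eq_pairs}
\dd(G_1G_2/F)\geq2\dd(G/F)-C\beta h(\eta),
\end{equation}
and both $(G_1,F)$ and $(G_2,F)$ are copies of $(G,F)$ over $M$.

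By (a) there is a scale $\rho$ with $h(\rho)\geq h(\eta)/C$ and
$C_0h(\rho)<h(\eta^{1/3})$. Then $\eta^{1/3}<\rho\ll\lambda$. As the pair is close, each
point of $Y_{G_1}$ is within $C\sqrt\eta$ of its projection to $\ker\ell_{G_2}$, and
this projection lies in $\Omega^{\eta^{1/3}}(G_2)$. By \eqref{eq_notgood}, the
projection is within $\rho/\lambda$ of $U(G_2)$. So the $s$-dimensional subspaces
$U(G_1)$ and $U(G_2)$ are within $C\rho/\lambda^2\leq\sqrt\rho$ of each other.

Thus $b=[U(G_1)]_{\sqrt\rho}$ has dimension zero over $G_1$ and over $G_2$. It follows
that $\dd(G_1G_2/F)\leq2\dd(G/F)-\dd(b/F)$. By \eqref{eq_pairs} and \eqref{eq_common},
$\dd(b)\leq C\beta h(\eta)$. From $b$ we can define a unit vector $x=(x_0,x')$ within
$C\sqrt\rho$ of $U(G_1)\subset\ker\ell_{G_1}$. Then
$\abs{x_0+a_{G_1}\cdot x'}\leq C\sqrt\rho$, which also forces $\abs{x'}\geq1/C$. Now (c)
gives $\dd(b)\geq h(\eta)/C$. For small $\beta$ this is a contradiction.
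\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_jump}]
Let $Z_r(F)=\{v(z):z\in\Cone^*,\ \abs{v(z)}\leq1,\ \abs{z_F}\leq\eta_r\}$. Some non-zero
$z\in\Cone^*$ has $z_F=0$, and then $v(z)\neq0$. So $Z_1(F)$ is $(1,\theta_1)$-wide.
Since $Z_{n+1}(F)\subset\R^n$ is not $(n+1,\theta_{n+1})$-wide, there is $r\leq n$ such
that $Z_r(F)$ is $(r,\theta_r)$-wide and $Z_{r+1}(F)$ is not $(r+1,\theta_{r+1})$-wide.
Let $W(F)$ be the span of $r$ vectors that show the former, chosen definably over
$M'$. The same definition gives $W(H)$.

Suppose the lemma fails for this $r$. Then every $v\in Z_r(H)$ lies in $Z_{r+1}(F)$,
and satisfies $\abs{v\cdot(q_F-q_H)}\leq2\eta_{r+1}$ by \eqref{eq_step}. Put
$\rho=\sqrt{\theta_{r+1}}$. Then $W(H)$ and $W(F)$ are within
$C\theta_{r+1}/\theta_r^2\leq\rho$ of each other, and
$\abs{v\cdot(q_F-q_H)}\leq\rho$ for all unit vectors $v\in W(H)$.

Work over $M'$. The rounding $[W(F)]_\rho$ has dimension zero over $F$ and over $H$,
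hence over $\tilde G$. By \eqref{eq_common} it has dimension zero. So there is a unit
vector $v$ of dimension zero within $C\rho$ of $W(H)$. As
$\abs{v\cdot q_F-v\cdot q_H}\leq C\rho$, the same reasoning shows that
$[v\cdot q_F]_\rho$ has dimension zero. This contradicts \eqref{eq_second}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_few}]
Work over $M'$. Let $t=a_1$, let $\varphi$ be the first column of $T^{-1}P_F$, and put
$f=\varphi-tq_F$. By \eqref{eq_split}, $f$ is a function of $G$. With the chain
\eqref{eq_chain}, let $E_j=([t]_{\sigma_j},[f]_{\sigma_j})$. Then $\dd'(E_j/E_{j+1})=0$.
Since $q_F$ is bounded, $E_j$ has dimension zero over $(F,[t]_{\sigma_j})$, so
\[
\dd'(E_j/F)\leq Ch(\sigma_j).
\]
By \eqref{eq_T}, the roundings $[a]_\veps$ and $[A_F]_\veps$ determine $f$ to within
$C\sqrt\veps\leq\sigma_m$. Hence $\dd'(E_m)\leq Ch(\veps)$, and there is $j\leq m-2$ with
\[
\dd'(E_{j+2}/E_j)\leq Ch(\veps)/m\leq Ch(\eta_r)/L.
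\]

Let $(t',f')$ be an independent copy of $(t,f)$ over $(F,E_j)$. If
$\abs{t-t'}\leq\sigma_{j+1}$, then $[t]_{\sigma_{j+1}}$ has dimension zero over $(F,E_j)$.
Its dimension over $F$ is then at most $Ch(\sigma_j)$, contrary to \eqref{eq_slopes}.
So $\abs{t-t'}>\sigma_{j+1}$. Since $q_F=(f'-f)/(t-t')$, the rounding $E_{j+2}$ and its
copy determine $q_F$ to within $C\sigma_{j+2}/\sigma_{j+1}\leq\sigma_0$. Therefore
\[
\dd'([q_F]_{\sigma_0}/E_j)\leq2\dd'(E_{j+2}/E_j).
\]
As $H$ is a copy of $F$ over $G$, the same bound holds for $q_H$. Adding
$\dd'(E_j/F)\leq Ch(\eta_r)/L$ completes the proof.
\end{proof}

\section*{The proof of Lemma~\ref{lem_normal}}\label{pf_normal}
Convexity plays no role in this section. The definition of a configuration is
symmetric in $G$ and $F$ up to sign and transposition, so every statement has a
mirror image. Here $C$ denotes constants depending only on $\Gamma$ and the lengths
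of $a$ and $p$. We begin with two ways to produce cheap approximations.
\begin{lemma}\label{lem_between}
Let $(G,F)$ be $\Gamma$-expanding. If a number $f$ is definable from $(G,e)$ and a
number $g$ from $(F,e)$, then the closed interval between them contains a number
$b$ with $\dd(b/e)\leq2\Gamma\cost(e)$. If $e$ is empty, the same holds when $g$ is
definable from an independent copy $G'$ of $G$ over $F$.
\end{lemma}
\begin{proof}
Both numbers lie in an $e$-definable set of size $N^{O(1)}$. Run a binary search in
this set. If the current median is between $f$ and $g$, call it $b$ and stop.
Otherwise pass to the half that contains both. The number $i$ of rounds is
$O(\log N)$, so $\dd(i)=0$. As $b$ is definable from $(f,e,i)$ and from $(g,e,i)$, we
have $\dd(b/Ge)=\dd(b/Fe)=0$; in the second case this uses independence. Hence
$\dd(b/e)\leq\cost(eb)\leq\Gamma\loss(eb)=\Gamma\loss(e)\leq2\Gamma\cost(e)$.
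\end{proof}
\begin{lemma}\label{lem_ratio}
Let $(G,F)$ and $(G',F)$ be $\Gamma$-expanding and satisfy \eqref{eq_split}, and let
$e$ have cost at most $c$ for both pairs. Let $\chi,\xi$ be $e$-definable affine
functions, and put $t=\chi(a_G)$, $t'=\chi(a_{G'})$ and $\psi=\xi(p_F)$. If $t'\neq0$,
then there is $b$ with $\abs{\psi-b}\leq\abs{t\psi/t'}$ and $\dd(b/e)\leq Cc$.
\end{lemma}
\begin{proof}
By \eqref{eq_split} there are $e$-definable functions $\varphi,f$ with
$t\psi=\varphi(F)-f(G)$ and $t'\psi=\varphi(F)-f(G')$. Lemma~\ref{lem_between} gives
$b_1$ between $\varphi(F)$ and $f(G)$ with $\dd(b_1/e)\leq Cc$. Then $\psi$ is within
$\abs{t\psi/t'}$ of $(b_1-f(G'))/t'$, which is definable from $(G',e,b_1)$. Apply
Lemma~\ref{lem_between} to $(G',F)$ and these two numbers.
\end{proof}

\paragraph{The function $h$}
Let $t$ be a coordinate of $a$ with $\dd(t/F)>0$. Its value $t'$ at an independent
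copy $G'$ of $G$ over $F$ differs from $t$. By Lemma~\ref{lem_between} there is a
number $b$ of dimension zero between them, which we add to the base. After
interchanging $G$ and $G'$ if necessary, $0<\abs{t-b}\leq\abs{t'-b}$. In the same way
we add a number $\sigma$ between these two distances. Replacing $t$ by
$(t-b)/\sigma$, we get $\abs{t}\leq1\leq\abs{t-t'}$. The existence of such a $G'$, with
$(G',F)$ a $\Gamma$-expanding configuration, passes to all copies of $(G,F)$. So we
may likewise arrange that an affine function $\psi$ of $p$ satisfies
$\abs{\psi}\leq1\leq\abs{\psi-\psi'}$, where $\psi'$ comes from a $\Gamma$-expanding
configuration $(G,F')$.

For an arbitrary $\alpha>0$ let $\kappa_t(\alpha)=\inf\{\dd(b):\abs{t-b}\leq\alpha\}$, and
define $\kappa_\psi$ similarly. For definable $\rho$ we have
$\kappa_t(\rho)=\dd([t]_\rho)=\kappa_t(\rho/2)$. Apply Lemma~\ref{lem_ratio} to $t-b_1$ and
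$\psi-b_2$, where $b_1,b_2$ approximate $t,\psi$. It gives
\begin{equation}\label{eq_kappa}
\kappa_\psi(2\alpha\alpha')\leq C\bigl(\kappa_t(\alpha)+\kappa_\psi(\alpha')\bigr)
\qquad\text{for }\alpha\leq1/2,
\end{equation}
and the mirror image holds too. Put $h=\kappa_t+\kappa_\psi$. Since $h(1)=0$, it follows
that at definable $\rho\leq1$ both $\kappa_t$ and $\kappa_\psi$ are at least $h/C$, and that
$h(\rho^2)\leq Ch(\rho)$.

Let $c>0$ be a small rational. Take a definable set of size $N^{O(1)}$ containing
$t$. For rational $y$, the medians that can occur in the first $y\log_2N$ rounds of
binary search cut the line into points and open intervals. The dimension of the
piece containing $t$ is a $1$-Lipschitz function of $y$ that goes from $0$ to
$\dd(t)$. Choose $y$ so that it lies in $[c,2c]$, and let $\alpha>0$ be the distance
from $t$ to the nearest cut. Then $\kappa_t(\alpha)\leq2c$. Also $\kappa_t(\alpha/2)\geq c$,
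because any number within $\alpha/2$ of $t$ determines the piece. In particular
$\alpha<1/2$, and \eqref{eq_kappa} gives $\kappa_\psi(2\alpha)<c'$ for some $c'=O(c)$.

In the same way we get $\alpha'$, definable from $F$, with $\kappa_\psi(\alpha')\leq2c'$ and
$\kappa_\psi(\alpha'/2)\geq c'$. So $\alpha'/2<2\alpha$. Lemma~\ref{lem_between} gives a
number $\rho$ of dimension zero between the two, which we add to the base. Then
$\kappa_t(\rho)=\kappa_t(\rho/4)\geq c$ and $\kappa_\psi(\rho)=\kappa_\psi(2\rho)\leq2c'$. Do this
for all small rational $c$, and let the scales be the numbers in $(0,1]$ that are now
definable. This proves (a).

\paragraph{The coordinates}
Let $X$ be a finite set of $N^{\dd(GF)+o(1)}$ copies of $(G,F)$, viewed as a bipartite
graph. Take an affine subspace of least dimension, say $j$, that contains $a_G$ for
$N^{-o(1)}\abs{X}$ of the edges, and discard the other edges. Next, repeatedly delete
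vertices whose degree is less than a quarter of the present average on their side,
keeping these two thresholds fixed. Half of the edges survive, and the degrees on the
two sides are then $N^{\dd(F/G)+o(1)}$ and $N^{\dd(G/F)+o(1)}$.

A \emph{box} is a $j$-dimensional parallelepiped in the chosen subspace. Let $V(c)$ be
the infimum of the volumes of boxes that contain $a_G$ for at least $N^{-c}\abs{X}$
edges. By the choice of $j$, we have $V(c)>0$ for infinitesimal $c\geq0$. We claim that
for standard $c>0$ and every scale $\rho$,
\begin{equation}\label{eq_spread}
V\bigl((1-1/2\Gamma)c\bigr)\leq\rho^{-j}V(c)\qquad\text{if }h(\rho)>Cc.
\end{equation}
Let $E=\{\abs{\chi_1},\dotsc,\abs{\chi_j}\leq1\}$ be a box competing for $V(c)$, and put
$e=(X,\chi_1,\dotsc,\chi_j)$. Let $(G,F)$ be generic over $e$ among the edges with
$a_G\in E$. Then $\cost(e)\leq c$. All edges of $X$ at $G$ are among these edges, so
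$\dd(F/Ge)=\dd(F/G)$. By expansion, $\dd(G/F)-\dd(G/Fe)\geq\cost(e)/\Gamma$. Hence if $G'$
is a generic neighbor of $F$ in $X$ over $(F,e)$, then the cost of $e$ for $(G',F)$ is at
most $(1-1/\Gamma)c$. If $\abs{\chi_i(a_{G'})}>1/\rho$ for some $i$, then
Lemma~\ref{lem_ratio} gives $\dd([\psi]_\rho)\leq Cc$, contrary to the assumption on $\rho$.
So $a_{G'}$ lies in the box $E$ dilated by $1/\rho$. The dilated box therefore contains
the vector $a$ for at least $N^{-(1-1/\Gamma)c-o(1)}\abs{X}$ edges, which proves
\eqref{eq_spread}.

A bounded number of applications of \eqref{eq_spread} divides $c$ by the constant in
(a). After that we may replace $\rho$ by $\sqrt\rho$ and repeat. The exponents of $\rho$
form a geometric series, so $V(c')\leq\rho^{-C}V(c)$ for all standard $c'>0$. Starting
from a suitable root of $\rho$ instead, we obtain a constant $C_1$ such that
\[
V(c')\leq\rho^{-1/2}V(c)\qquad\text{if }h(\rho)>C_1c.
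\]
By saturation, one infinitesimal $c'>0$ satisfies this for all scales $\rho$ and all
rational $c>0$. Take a box competing for $V(c')$ of volume at most $2V(c')$. Let $\bar a$
be the coordinates that identify it with $[-1,1]^j$, and keep only the edges with $a_G$
in it.

Let $\chi$ have gradient of length at least $1$, and let $h(\rho)>C_1c$. The part of the
cube where $\abs{\chi}\leq\rho$ fits in a box of volume at most
$C\rho V(c')\leq C\sqrt\rho\,V(c)<V(c)$, as $\rho$ is infinitesimal. So
\begin{equation}\label{eq_thin}
\text{at most $N^{\dd(GF)-c+o(1)}$ of the remaining edges satisfy }\abs{\chi(\bar a)}\leq\rho.
\end{equation}
Repeat the construction for $p$, starting from the remaining edges. Finally, add the
resulting set of edges and both coordinate systems to the base, and let $(G,F)$ be a
generic edge. This enlargement has cost zero, and \eqref{eq_thin} with its mirror image
gives (c).

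For (b), choose the witnesses $G'$ and $F'$ independent of the enlargement over $(G,F)$.
Then $(G',F)$ and $(G,F')$ remain $\Gamma$-expanding. Lemma~\ref{lem_ratio}, applied to
$t-[t]_{\rho/2}$ and a definable affine function of $p$ with value in $[-1,1]$,
approximates that value to within $\rho$ by a number of dimension at most $Ch(\rho)$.
The mirror image handles functions of $a$. \qed

\section*{The proof of Lemma~\ref{lem_labels}}\label{pf_labels}
We use the partition theorem of Matou\v{s}ek \cite{matousek} in the following weak form.
For every $\gamma>0$ there is $R=R(k,\gamma)$ such that every finite $\A\subset\R^k$ with
$\abs{\A}\geq2$ can be partitioned into at most $R$ parts, each of size at most
$\abs{\A}/2$, so that the parts cut by any closed halfspace contain at most
$\gamma\abs{\A}$ points in total. Here a part is \emph{cut} if it meets both the halfspace
and its complement.

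Put $\kappa=2^{-k-3}(k+1)^{-2}$.
\begin{lemma}\label{lem_rank}
Let $G$ be drawn uniformly from a set of neighbors of $F$ in which less than a quarter of
the ordered pairs are close. Then there are $x\in\Omega_F$ and numbers $y,y'$ with
$y'-y>\tau\max(\abs{y},\abs{y'})+\delta$ such that each of the events $l_G(x)\leq y$ and
$l_G(x)\geq y'$ has probability at least $\kappa$.
\end{lemma}
\begin{proof}
For each $x$ let $y(x)$ be the least and $y'(x)$ the greatest number for which the two
events have probability at least $\kappa$. Then $l_G(x)$ falls outside $[y(x),y'(x)]$ with
probability less than $2\kappa$. Let $w(x)$ be the endpoint of larger absolute value, and
suppose that $y'(x)-y(x)\leq\tau\abs{w(x)}+\delta$ for all $x\in\Omega_F$.

Call $G$ \emph{large} if $\abs{w(x_G)}>\delta/\tau$ for some $x_G\in Y_G$. Suppose at least
half of the $G$'s are large, and draw $G_0,\dotsc,G_k$ independently. As
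$2^{-k-1}>2\kappa k(k+1)$, with positive probability all of them are large and
$l_{G_i}(x_{G_j})\in[y(x_{G_j}),y'(x_{G_j})]$ for all $i\neq j$. The matrix with entries
$l_{G_i}(x_{G_j})/w(x_{G_j})$ is then entrywise within $2\tau$ of the matrix with zeros on
the diagonal and ones elsewhere. The latter has least singular value $1>2\tau(k+1)$. So
our matrix has rank $k+1$, which is impossible for functionals on $\R^k$.

Thus more than half of the $G$'s are not large. For each of them, $(G,G')$ is close for
a fraction at least $1-2k\kappa\geq1/2$ of the $G'$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_labels}]
Choose $\nu\in(0,1/2)$ so that $-(1-u)\ln(1-u)+u\ln(2/u)\leq(\beta\ln2)/4$ for all
$u\in[0,\nu]$. Choose an integer $J$ with $(1-\kappa/2)^J<\nu$. For every $\A\subset\LL$ with
at least two elements fix a partition as above, with $\gamma=1/4J$. These partitions do
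not depend on $F$.

For each $F$ we build a tree of subsets of $\LL$ with root $\LL$. Let $m(\A)$ be the number
of neighbors $G$ of $F$ with $l_G\in\A$. A node $\A$ is a \emph{leaf} if these neighbors
form at least $\nu^2m(\A)^2/4$ close pairs. In particular, nodes with at most one element
are leaves.

At any other node, start with $\B=\emptyset$. As long as $m(\A\setminus\B)\geq\nu m(\A)$,
apply Lemma~\ref{lem_rank} to the neighbors counted by $m(\A\setminus\B)$. Consider the
parts of $\A$ cut by one of the halfspaces $\{l:l(x)\leq y\}$ and $\{l:l(x)\geq y'\}$. If
they account for at least a $\kappa/2$ fraction of these neighbors, add them to $\B$ and
continue. The process ends within $J$ rounds, in one of two ways.
\begin{enumerate}
\item The cut parts account for less. Then the two halfspaces contain whole parts $\A_1$
and $\A_2$ with $m(\A_i)\geq\kappa\nu m(\A)/2R$. Since $\tau<1$, we have $l\prec_Fl'$ for all
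$l\in\A_1$ and $l'\in\A_2$. We record the ordered pair $(\A_1,\A_2)$, and let the children
of $\A$ be all its parts.
\item We reach $m(\A\setminus\B)<\nu m(\A)$. Here $0<\abs{\B}\leq2J\gamma\abs{\A}=\abs{\A}/2$. We
record $\B$, and let the children of $\A$ be $\B$ and the two halves of $\A\setminus\B$ in a
fixed ordering of $\LL$.
\end{enumerate}
Each child has at most half the size of its parent, and each node has at most
$R^2+2^R$ possible records. Let $\Lambda(G,F)$ be the sequence of records on the path from
the root to the leaf containing $l_G$, with parts named by their indices. There are at
most $(2\abs{\LL})^K$ labels for a suitable $K$. If $\Lambda(G,H)=\Lambda(G,F)$, then the trees
of $H$ and $F$ have the same nodes and records along this path.

Suppose the first alternative of the lemma fails. Then at each node of the first kind in
the tree of $F$, one of $\A_1,\A_2$ contains no $l_G$ with $G\in\Fam$. Choose
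$\alpha=\alpha(k,\beta)\in(0,1/2)$ so small that
\[
R^\alpha(1-\kappa\nu/2R)^{1-\alpha}\leq1,\qquad
(1-u)^{1-\alpha}+2^\alpha u^{1-\alpha}\leq2^{\alpha\beta/2}\quad\text{for }u\in[0,\nu].
\]
The second condition can be met because the two sides agree at $\alpha=0$, the derivative
of the left side there is at most $(\beta\ln2)/4$, and its second derivative is bounded
uniformly in $u$. Let $m_*$ be the maximum of $m$ over the leaves. We claim that every node
satisfies
\[
\abs{\{G\in\Fam:l_G\in\A\}}\leq m_*^\alpha\,m(\A)^{1-\alpha}\abs{\A}^{\alpha\beta/2}.
\]
This is clear for leaves. For nodes of the first and second kind it follows by induction
from the concavity of $u^{1-\alpha}$ and, respectively, the first and second condition on
$\alpha$. At the root we obtain
$m_*\geq(\abs{\Fam}/\Delta)^{1/\alpha}\abs{\LL}^{-\beta/2}\Delta$. The corresponding leaf
supplies $\nu^2m_*^2/4$ close pairs, which is the second alternative.
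\end{proof}

\section*{The linear bound and other questions}
Since the proof passes through an ultrapower, it gives no rate for the $o(1)$ in the
exponent. We end with three questions.
\begin{enumerate}
\item B\'ar\'any's inequality \eqref{eq_barany} remains open. Is the number of flags at
least bounded by $N\log^{c}N$ with $c=c(d)$?
\item Does Theorem~\ref{thm_hasse} hold with $\veps=0$? Equivalently, do the Hasse diagrams
of $d$-dimensional polytopes have bounded degeneracy?
\item The proof uses that the faces are flat. Does Theorem~\ref{thm_flags} hold for regular
cell decompositions of spheres whose face posets are lattices?
\end{enumerate}

\end{document}
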